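\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newenvironment{dem}{\noindent\textbf{Proof.}\par}{\hfill$\Box$\par\medskip}

\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\Z{\mathbb Z}
\def\e{\epsilon}
\def\be{{\bf e}}
\def\Ca{{\cal C}}
\def\Fa{{\cal F}}
\def\Sa{{\cal S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\av}{av}

\title{Beyond planar maps: a first order phase transition\\
for lattice gauge theories in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\bf Abstract}
We prove that Wilson's lattice gauge theory on $\Z^d$, with any non-trivial
compact gauge group, has a first order phase transition when $d$ is large
enough. It takes place near the point predicted by mean field theory. For
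$U(N)$ and $SU(N)$, the threshold on $d$ and the lower bound on the latent heat
do not depend on $N$, so that the transition survives in the 't~Hooft limit. It
lies far inside the disc of convergence of the generating function of planar
maps which describes this matrix model for small parameters.

\medskip\noindent
{\it Keywords:} Matrix models, lattice gauge theory, phase transition,
reflection positivity, map enumeration.

\medskip\noindent
{\it Mathematics Subject Classification:} 81T25, 82B26, 60B20, 05C30.

\section{Introduction}

Since the work of 't~Hooft \cite{tH}, integrals over several large matrices have
been studied through the planar maps which appear in their formal expansion.
Guionnet and Maurel-Segala \cite{GM} justified this for small parameters. They
showed that Schwinger--Dyson's equations then have a unique bounded solution,
that this solution enumerates colored planar maps, and that it is the limit of
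the matrix model, given convexity or a cut-off. The result has been extended to
unitary matrices \cite{CGM}, to all orders (see \cite{PS}) and to convex
potentials which are not small \cite{GS}. Much less is known for large
non-convex potentials (see \cite{GM2}), and in general even the convergence of
the free energy is open (see \cite{Je}). One would like to know whether the
regime described by planar maps ends with a phase transition, and whether this
transition can be read on their generating function.

We shall answer both questions, in high dimension, for Wilson's lattice version
\cite{Wi} of the theory for which the planar expansion was invented. The
transition turns out to be present at every finite $N$.

Let $G$ be a closed subgroup of $U(N)$ with no non-zero invariant vector. (Any
compact group with a non-trivial irreducible representation is covered, by
taking its image.) Put $\tr=N^{-1}{\rm Tr}$. To each oriented link $e$ of the
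torus $(\Z/L\Z)^d$ we attach a matrix $U_e\in G$, and to the reversed link we
attach $U_e^*$. If $p$ is a plaquette, that is a unit square, with consecutive
sides $e_1,\dots,e_4$, we let $W_p=\re\tr(U_{e_1}U_{e_2}U_{e_3}U_{e_4})$. With
$dU$ the Haar probability measure, the partition function and the free energy
are
$$
Z_L=\int e^{N^2\beta\sum_pW_p}\prod_e dU_e,\qquad
\beta=\frac{b}{2(d-1)},\qquad
F(b)=\lim_{L\to\infty}\frac{\log Z_L}{N^2dL^d}.
$$
The function $F$ is convex. The numbers $u(b\pm)=4F'(b\pm)$ are the largest and
the smallest mean value of the plaquettes among translation invariant Gibbs
states on $\Z^d$. A first order phase transition is a jump of $u$.

For small $b$ there is no transition \cite{OS,SZZ}. The large $N$ limit was
computed in this regime by Chatterjee \cite{Ch}, and was written as a sum over
planar maps by Borga, Cao and Shogren-Knaak \cite{BCS}. Gross and Witten
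\cite{GW} found a transition at $N=\infty$ when $d=2$, where the model reduces
to one matrix, and suggested that there is also one in four dimensions. Mean
field theory, from Balian, Drouffe and Itzykson \cite{BDI} on, predicts a first
order transition for large $d$ (see the review \cite{DZ}), and Creutz \cite{Cr}
observed it numerically for $SU(2)$ and $d=5$. Rigorously, transitions are known
for finite groups \cite{We,KS}, for $U(1)$ \cite{Gu,FS}, on lattices with one
short periodic direction \cite{BS}, and when $W_p$ is replaced by a sharply
peaked function of it \cite{ES}. To our knowledge, none had been proved for the
above action on $\Z^d$ with $G=SU(N)$, nor at $N=\infty$ for any $d\ge3$.

To locate the transition we need the one-link integral. For $N\times N$ matrices
let $\langle X,Y\rangle=\re\tr(X^*Y)$, and set
$$
\Lambda(H)=\frac1{N^2}\log\int_G e^{N^2\langle H,U\rangle}dU,\qquad
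\Lambda^*(m)=\sup_H\{\langle H,m\rangle-\Lambda(H)\},
$$
$$
\phi(b)=\sup_m\Big\{\frac b4\tr\big((m^*m)^2\big)-\Lambda^*(m)\Big\},\qquad
b_G=\inf\{b\ge0:\phi(b)>0\}.
$$
We shall see that $0<b_G<\infty$, and that $F\to\phi$ as $d\to\infty$. This does
not exclude a steep but smooth crossover at each finite $d$. Our main result
does.

\begin{theo}\label{main}
There exists $\delta_0>0$ with the following property. For all $\e>0$ there is
$d_0$ such that, for all $d\ge d_0$, one can find $b_t$ with
$$|b_t-b_G|\le\e,\qquad u(b_t-)\le\e,\qquad u(b_t+)\ge\delta_0.$$
In particular, for $d$ large, $F$ is not differentiable and two translation
invariant Gibbs states coexist at $b_t$. For the groups $U(N)$, $N\ge1$, and
$SU(N)$, $N\ge2$, the numbers $\delta_0$ and $d_0$ can be chosen independently
of $N$.
\end{theo}

Let now $G=U(N)$, and let $w(b)$ be the generating function of planar maps which
gives the large $N$ limit of $\E[W_p]$ for small $b$ (it is described in
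section \ref{maps}).

\begin{theo}\label{planar}
There are absolute constants $c,C>0$ such that the following holds for all $d$
large enough.
\begin{itemize}
\item The series $w(b)$ converges for $|b|\le c\sqrt d$, where it satisfies
$|w(b)|\le C|b|/d$.
\item Every limit point of $F$ as $N\to\infty$ has a point of
non-differentiability in $(0,7)$, and $\liminf_N u(b-)\ge c$ for all $b\ge7$.
\end{itemize}
Hence, for $7\le b\le c\sqrt d$, the sum over planar maps converges but is not
the limit of the matrix model.
\end{theo}

That the strong coupling series does not see the transition in high dimension
was predicted by Drouffe, Parisi and Sourlas \cite{DPS}.

As in the work of Biskup and Chayes \cite{BC} on spin systems, we show that an
interval of values is forbidden for $u$. Their argument rests on an infrared
bound for the spins. It is not available here, because gauge invariance destroys
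the correlations between distinct links. We work instead with a local average
$v_x$ of the plaquettes around a site $x$, and we proceed in three steps.

$\bullet$ We first prove that $v$ varies slowly (section \ref{rp}). Reflection
positivity reduces this to the effect on the free energy of a perturbation which
alternates along one axis. This effect is of order one per site, far below the
error of the mean field approximation (section \ref{mf}). The main observation
is that diagonal reflections make the free energy convex in the \emph{number of
axes} along which the perturbation alternates. With $d/2$ axes, mean field
theory is accurate enough.

$\bullet$ We then prove that if $v$ is small around $x$, it is very small at $x$
(section \ref{gap}). Schwinger--Dyson's equations for one link make this step
uniform in $N$ (section \ref{sd}).

$\bullet$ A Peierls argument in a two-dimensional plane concludes
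(section \ref{trans}).

The dimension $d_0$ given by the proof is very large, and we say nothing about
$d=4$. We do not prove deconfinement for $b>b_t$, nor that $w$ gives the large
$N$ limit on the whole interval $b<b_t$.

\section{One-link integrals and Schwinger--Dyson's equations}\label{sd}

\subsection{Notations}
We write $\|X\|$ for the operator norm, $\|X\|_q=(\tr|X|^q)^{1/q}$, and $\av$
for a uniform average. Relative entropy is normalized as
$\Sa(\nu|\mu)=N^{-2}\int\log\frac{d\nu}{d\mu}\,d\nu$, and so is mutual
information. We let
$$\mu_H(dU)=e^{N^2(\langle H,U\rangle-\Lambda(H))}dU,\qquad
M(H)=\int U\,d\mu_H=\nabla\Lambda(H).$$
Since $G$ has no invariant vector, $M(0)=0$ and $\Lambda\ge0$. Clearly
\begin{equation}\label{lip}
|\Lambda(H)-\Lambda(H')|\le\|H-H'\|_1,\qquad
\Big|\log\frac{d\mu_H}{d\mu_{H'}}\Big|\le2N^2\|H-H'\|_1.
\end{equation}

\subsection{What we need from the group}
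The group will enter only through the following hypothesis.

\medskip\noindent
{\bf (H)} {\it There are numbers $b_0\ge b_G+\frac12$ and $\delta_*\in(0,1]$,
a function $\ell:(0,\infty)\to(0,\infty)$ and a continuous non-decreasing
function $\chi:[0,\infty)\to[0,\infty)$ such that
\begin{enumerate}
\item[{\bf (H1)}] $\Lambda(H)\ge\ell(t)$ if $H$ is in the real span of $G$,
$\|H\|\le b_0$ and $\|H\|_1\ge t$;
\item[{\bf (H2)}] $\|M(H)\|\le\chi(\|H\|)$ if $\|H\|_2\le\delta_*$, and
$\chi(b_0a)^3<a$ for all $a\in(0,1]$.
\end{enumerate}}

\begin{prop}\label{hyp}
Every $G$ satisfies {\bf (H)}. For $N$ larger than some $N_0$, the groups $U(N)$
and $SU(N)$ all satisfy it with $b_0=7$ and the same $\delta_*,\ell,\chi$.
\end{prop}

\begin{dem}
$\bullet$ Fix $G$. If $H\ne0$ is in the span of $G$, the centered variable
$\langle H,U\rangle$ is not identically zero, so that $\Lambda(H)>0$. This gives
(H1) by compactness. It also shows that $M(H)\neq 0$, hence $b_G<\infty$. Take
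$b_0=b_G+1$. For a constant $K_G$ we have $\|M(H)\|\le K_G\|H\|$, and
$\|H\|\le\sqrt N\|H\|_2$. Thus (H2) holds with
$\chi(h)=K_G\min(h,\sqrt N\delta_*)$ if $\delta_*$ is small.

$\bullet$ Let $G$ be $U(N)$ or $SU(N)$. A Haar element of $U(N)$ is the product
of a Haar element of $SU(N)$ and of ${\rm diag}(e^{i\alpha},1,\dots,1)$, with
$\alpha$ uniform and independent. Hence the functions $\Lambda$ of the two
groups differ by at most $2\|H\|/N$. By \cite{GW} (see \cite{Jo} for a proof),
$$\lim_{N\to\infty}\Lambda(hI)=\frac{h^2}4\quad(0\le h\le1),\qquad
\lim_{N\to\infty}\Lambda(hI)=h-\frac12\log h-\frac34\quad(h\ge1).$$
For $U(N)$, invariance and convexity give
$\Lambda(H)=\Lambda(|H|)\ge\Lambda(\|H\|_1I)$. For a given $t$, this yields a
uniform lower bound in (H1) for all but finitely many of our groups, and the
first point takes care of the others.

By symmetry $m=M(5I)$ is a real multiple of $I$. By convexity this multiple
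converges to $9/10$, and $\Lambda^*(m)\to\frac14+\frac12\log5<1.055$. Since
$\frac{6.5}4(9/10)^4>1.066$, we get $b_G\le6.5$ for $N$ large.

We turn to (H2). Multiplying on both sides by elements of $G$, we can assume
that $H$ is diagonal, with complex entries $h_i$. Then $M=M(H)$ commutes with
the diagonal elements of $G$, so it is diagonal. For $i\ne j$ the matrix unit
$E_{ij}$ belongs to the complexified Lie algebra. Integrating $\overline{U_{ji}}$
by parts along the derivation $\partial U=E_{ij}U$, $\partial U^*=-U^*E_{ij}$,
we find the Schwinger--Dyson equation
$$\frac2NM_{ii}=\int\big(h_i|U_{ji}|^2-\bar h_jU_{ji}U_{ij}\big)d\mu_H.$$
We sum it over a set $S$ of indices $j\ne i$. Rows and columns of $U$ are unit
vectors and $\int|U_{ii}|^2d\mu_H\ge|M_{ii}|^2$,  so that
\begin{equation}\label{sdineq}
\frac{2|S|}N|M_{ii}|\le\|H\|(1-|M_{ii}|^2)+\max_{j\in S}|h_j|.
\end{equation}
Taking all $j\neq i$ gives $\|M\|\le2\|H\|$. Next, let $\psi(h)\in[0,1)$ be the
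solution of $2\psi=h(1-\psi^2)$, and take $S=\{j\ne i:|h_j|\le\eta\}$. Since
$x\mapsto2x-h(1-x^2)$ has slope at least $2$ on $[0,1]$, \eqref{sdineq} gives
$$\|M\|\le\psi(\|H\|)+\frac\eta2+\frac1N+\frac{\|H\|_2^2}{\eta^2}.$$
Given $\eta$, we can therefore choose $N_0$ and $\delta_*$ so that the first
part of (H2) holds with $\chi(h)=\min(2h,\psi(h)+\eta)$.

Finally $\psi(7a)^3<a$ for $a>0$. Otherwise $x=\psi(7a)>0$ would satisfy
$2x\le7x^3(1-x^2)\le7x/4$. As $(14a)^3<a$ near the origin, we conclude by
compactness that $\chi(7a)^3<a$ on $(0,1]$ when $\eta$ is small.
\end{dem}

In sections \ref{sd} to \ref{trans}, $K$ denotes constants which depend only on
$b_0,\delta_*,\ell,\chi$. Likewise, no other constant or threshold depends on
$G$ or $N$ except through these data. By Proposition \ref{hyp} this accounts for
the last sentence of Theorem \ref{main}, the finitely many groups with
$N\le N_0$ being treated one by one.

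\begin{lem}\label{phi}
The supremum defining $\phi(b)$ is attained at a matrix of the form $M(H)$.
Moreover $b_G\ge\delta_*$, and $\phi(b)\ge c_1(b-b_G)$ for $b\ge b_G$, with
$c_1=\delta_*^2/(4b_0^2)$.
\end{lem}

\begin{dem}
The function $\Lambda^*$ is lower semicontinuous and infinite outside the convex
hull of $G$. So there is a maximizer $m$, and $\|m\|\le1$. The convex function
$\frac b4\|\cdot\|_4^4$ lies above its tangent at $m$, whose slope is
$H=b\,mm^*m$. Hence $m$ also maximizes $\langle H,\cdot\rangle-\Lambda^*$, that
is $m=M(H)$.

If $b_G<b\le b_0$ then $m\neq0$. If we had $\|H\|_2\le\delta_*$, the number
$a=\|m\|^3$ would satisfy $a\le\chi(b_0a)^3$, against (H2). Thus
$\delta_*<\|H\|_2\le b\|m\|_4^2$. This gives $b\ge\delta_*$ and, using $m$ as a
test matrix, $\phi(b')\ge c_1(b'-b)$ for $b'\ge b$. We let $b$ decrease to
$b_G$.
\end{dem}

\subsection{Products of three matrices}
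For $\rho\ge0$, let
$$D_\rho(X)=\tr(|X|-\rho)_+=\sup_{\|C\|\le1}\{\langle C,X\rangle-\rho\|C\|_1\}.$$
This convex function is the $\|\cdot\|_1$-distance from $X$ to the ball
$\{\|Y\|\le\rho\}$, a closest point being obtained by truncating the singular
values. If $X$ and $X'$ are contractions, then
$D_{\rho\rho'}(XX')\le D_\rho(X)+D_{\rho'}(X')$. We also introduce the compact
convex sets
$$\Ca_\theta(H_1,\dots,H_k)=\Big\{\int U_1\cdots U_k\,d\nu\ :\
\Sa(\nu\,|\,\mu_{H_1}\otimes\dots\otimes\mu_{H_k})\le\theta\Big\}.$$
By \eqref{lip},
\begin{equation}\label{change}
\Ca_\theta(H_1,H_2,H_3)\subset\Ca_{\theta'}(H_1',H_2',H_3')\qquad
\mbox{if }\ \theta'\ge\theta+2\sum_i\|H_i-H_i'\|_1.
\end{equation}

\begin{lem}\label{product}
For each $\lambda>0$ there is a concave non-decreasing function
$\omega_\lambda$, depending only on $\lambda$, with $\omega_\lambda(0+)=0$ and
the following property. If $\|M(H_i+C)\|\le\rho_i$ for all $\|C\|\le\lambda$ and
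$i=1,2,3$, then $D_{\rho_1\rho_2\rho_3}(X)\le\omega_\lambda(\theta)$ for all
$X\in\Ca_\theta(H_1,H_2,H_3)$.
\end{lem}

\begin{dem}
We prove the same statement for $k$ factors, with a function $\omega^{(k)}$, by
induction on $k$. If $k=1$ and $\|C\|\le1$, the entropy inequality gives
$$\lambda\langle C,X\rangle\le\theta+\Lambda(H_1+\lambda C)-\Lambda(H_1)
\le\theta+\lambda\rho_1\|C\|_1,$$
and we take $\omega^{(1)}(\theta)=\theta/\lambda$.

Let $k\ge2$, let $(U_1,\dots,U_k)$ have the law $\nu$ which defines $X$, and put
$V=(U_2,\dots,U_k)$. By the chain rule, the law of $U_1$ given $V$ has mean
entropy at most $\theta$ with respect to $\mu_{H_1}$. Let $\bar U$ be the average
of $n$ samples of this conditional law, independent given $V$. Then
$\E\|\bar U-\E[U_1|V]\|_2\le n^{-1/2}$, and so
$\E D_{\rho_1}(\bar U)\le n^{-1/2}+\theta/\lambda$ by the case $k=1$.

The mutual information of $\bar U$ and $V$ is at most $n\theta$. Therefore the
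law of $V$ given $\bar U$ has mean entropy at most $(n+1)\theta$ with respect to
$\mu_{H_2}\otimes\dots\otimes\mu_{H_k}$. Since
$X=\E\big[\bar U\,\E[U_2\cdots U_k|\bar U]\big]$, the convexity of $D_\rho$ and
the concavity of $\omega^{(k-1)}$ yield
$$D_{\rho_1\cdots\rho_k}(X)\le\omega^{(k)}(\theta):=\inf_{n\ge1}
\Big\{n^{-1/2}+\frac\theta\lambda+\omega^{(k-1)}((n+1)\theta)\Big\}.$$
This function is concave, non-decreasing, and tends to zero at the origin.
\end{dem}

\section{The free energy in high dimension}\label{mf}

From now on $L$ is a large even integer and $d\ge4$. Unless stated otherwise,
$b\in[\delta_*/2,b_0]$. If $A$ is a set of directions, an $A$-plaquette is a
plaquette whose two directions belong to $A$.

\begin{prop}\label{meanfield}
\begin{enumerate}
\item We have $\phi(b)\le F(b)\le\phi(b)+Kd^{-1/5}$.
\item Let $n=\lfloor d/2\rfloor$, $k=d-n$, $A=\{k+1,\dots,d\}$ and
$0\le\eta\le1$. Give to each $A$-plaquette the coupling
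$\beta(1+\eta(-1)^{x_1+\dots+x_k})$, where $x$ is any of its corners, and keep
$\beta$ for the other plaquettes. The free energy of this model, normalized as
$F$, is at most $F(b)+K(\eta^2+d^{-1/5})$.
\end{enumerate}
\end{prop}

The proof conditions on noisy observations of the links, a device known from
mean field bounds for spin systems \cite{El,EM}.

\medskip
\begin{dem}
$\bullet$ Let $m=M(H)$ be as in Lemma \ref{phi}. Orient all links from even to
odd sites and let them be independent with law $\mu_H$. Each link has entropy
$\Lambda^*(m)$ and each plaquette has mean $\tr(mm^*mm^*)$. As there are
$(d-1)/2$ plaquettes per link, the Gibbs variational principle gives
$F\ge\phi$.

$\bullet$ Consider arbitrary couplings $\beta_p\in[0,2\beta]$, with partition
function $Z$ and Gibbs measure $\nu$. Then
\begin{equation}\label{gibbs}
N^{-2}\log Z=\sum_p\beta_p\E[W_p]-\Sa(\nu|{\rm Haar}).
\end{equation}
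Let $s=d^{-1/5}$. For $1\le j\le4$ put $Y^j_e=U_e+s^{-1/2}\xi^j_e$, where the
$\xi_e^j$ are independent matrices with independent complex Gaussian entries of
variance $1/N$, and reversing a link takes the adjoint. Let $\Fa_j$ be generated
by $Y^1,\dots,Y^j$, and let
$$m^j_e=\E[U_e|\Fa_j],\qquad a_e=\big(\E\|m_e^4\|_4^4\big)^{1/4}\in[0,1].$$
Number the sides $e_1,\dots,e_4$ of each plaquette in cyclic order. In the first
term of \eqref{gibbs} we replace $U_{e_j}$ by $m^j_{e_j}$, for $j=1,\dots,4$ in
turn.

Before step $j$, this term reads $\sum_e\E\langle X_e,U_e\rangle$. Here $X_e$ is
a sum, over the plaquettes whose $j$-th side is $e$ (up to orientation), of
$\beta_p$ times a product of three contractions. Each of these is either
$\Fa_{j-1}$-measurable or the matrix $U_f$ of another side $f$. Replacing these
$U_f$ by $Y^j_f$ gives an $\Fa_j$-measurable matrix $X_e'$. Two plaquettes
containing $e$ have no other common link. So, given $U$ and $\Fa_{j-1}$, the
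terms of $X_e'-X_e$ are independent and centered, and
$$\E\|X_e'-X_e\|_2^2\le2d(2\beta)^2(1+1/s)^3\le Kd^{-2/5}.$$
The error made at step $j$ is therefore
$\E\langle X_e-X_e',U_e-m^j_e\rangle\le Kd^{-1/5}$ per link. After the four
steps, H\"older's and Jensen's inequalities bound the contribution of $p$ by
$\beta_p\prod_{e\in p}a_e$.

Given $U$, each $Y_e^j$ has entropy $s$ with respect to pure noise. The mutual
information of $U$ and $(Y^1,\dots,Y^4)$ is thus at most $4s$ per link. By
superadditivity of the entropy with respect to a product measure,
$$\Sa(\nu|{\rm Haar})\ge\sum_e\big(\E\Lambda^*(m_e^4)-4s\big)
\ge\sum_e\Big(\frac b4a_e^4-\phi(b)-4s\Big).$$
Each link lies in $2(d-1)$ plaquettes, and we obtain
\begin{equation}\label{upper}
N^{-2}\log Z\le dL^d\big(\phi(b)+Kd^{-1/5}\big)+
\sum_p\Big(\beta_p\prod_{e\in p}a_e-\frac\beta4\sum_{e\in p}a_e^4\Big).
\end{equation}
The terms with $\beta_p=\beta$ in the last sum are non-positive. This proves the
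first point.

$\bullet$ For the second point, let $a_\pm^4$ be the average of $a_e^4$ over the
links with direction in $A$ on which $(-1)^{x_1+\dots+x_k}=\pm1$, and let
$a_0^4$ be its average over the other links. The $A$-plaquettes contribute to
the last sum of \eqref{upper} at most
$$\beta L^d\binom n2\frac\eta2(a_+^4-a_-^4)\le
\beta L^d\frac{n^2}4\big((a_+^2-a_-^2)^2+\eta^2\big).$$
There are $nkL^d$ plaquettes with exactly one direction in $A$. By H\"older's
inequality their average contribution is at most
$$\beta\Big(a_+a_-a_0^2-\frac14(a_+^4+a_-^4+2a_0^4)\Big)
\le-\frac\beta4(a_+^2-a_-^2)^2.$$
Since $k\ge n$, the whole sum is at most $\beta L^dn^2\eta^2/4\le KdL^d\eta^2$.
We conclude with $\phi\le F$.
\end{dem}

\section{Reflection positivity and the energy density}\label{rp}

Let $\E_L$ be the expectation on the torus, and let $\PP$, with expectation
$\E$, be a weak limit point as $L\to\infty$. It is a Gibbs state on $\Z^d$. We
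write $\be_i$ for the unit vectors, $u_x$ for the average of $W_p$ over the
plaquettes with a corner at $x$, and $u_x^A$ for the same average over
$A$-plaquettes.

We use the chessboard estimate \cite{FILS,Bi} in two forms.
\begin{enumerate}
\item[{\bf (C1)}] Let $\Phi(a_1,\dots,a_{2q})>0$ be invariant under cyclic
shifts, and assume that its square is at most
$\Phi(a_1,\dots,a_q,a_q,\dots,a_1)\,\Phi(a_{2q},\dots,a_{q+1},a_{q+1},\dots,a_{2q})$.
Then it is at most $\prod_i\Phi(a_i,\dots,a_i)^{1/2q}$.
\item[{\bf (C2)}] Let a torus be cut into $Q$ blocks by one or two orthogonal
families of equally spaced hyperplanes, each of even cardinality. Consider a
measure which is invariant and reflection positive with respect to these
hyperplanes. If $f_B\ge0$ depends only on the closed block $B$, then
$\E\prod_Bf_B\le\prod_B(\E\widetilde f_B)^{1/Q}$, where $\widetilde f_B$ is the
product of the $Q$ copies of $f_B$ obtained by successive reflections.
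\end{enumerate}

\subsection{Reflections between sites}
For a function $h$ on the sites with $|h|\le1/2$, let $Z_A(h)$ be the partition
function in which $A$-plaquettes have the coupling
$\beta\prod_{x\in p}(1+h_x)^{1/4}$ and the others have the coupling $\beta$. With
$\kappa_A=\beta\binom{|A|}2$, a Taylor expansion of the couplings gives
\begin{equation}\label{taylor}
\Big|\log\frac{Z_A(h)}{Z_L}-\log\E_Le^{N^2\kappa_A\sum_xh_xu_x^A}\Big|
\le KN^2\kappa_A\sum_xh_x^2 .
\end{equation}
The left hand side vanishes if $h$ does not depend on the coordinates in $A$.

\begin{lem}\label{copy}
Let $j$ be any direction, and let $h^{j,y}$ be the function whose value at $x$
is that of $h$ at the site obtained by changing $x_j$ into $y$. Then
$Z_A(h)\le\prod_{y\in\Z/L\Z}Z_A(h^{j,y})^{1/L}$.
\end{lem}

\begin{dem}
We follow \cite{OS}. Cut the torus in two halves by two hyperplanes orthogonal
to $\be_j$ which pass between sites. By a gauge transformation, the links which
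are cut can be set equal to the identity. A plaquette which is cut then has two
other sides $f$ and $f'$, mirror images of each other. It contributes
$\exp(N^2\beta\langle c_fU_f,c_{f'}U_{f'}\rangle)$, where
$c_f=\prod_{x\in f}(1+h_x)^{1/4}$ for an $A$-plaquette and $c_f=1$ otherwise.
The kernel $e^{N^2\beta\langle X,Y\rangle}$ is positive definite. Hence $Z_A(h)$
is the scalar product of two vectors, each of which depends only on the values
of $h$ in one half. The Cauchy--Schwarz inequality gives the hypothesis of
{\bf (C1)}.
\end{dem}

\begin{lem}\label{lln}
If $F$ is differentiable at $b$, then $\av_{x\in\Gamma}u_x$ converges to $u(b)$
in $\PP$-probability as the cardinality of the finite set $\Gamma\subset\Z^d$
goes to infinity.
\end{lem}

\begin{dem}
Let $A$ contain all the directions, so that $\kappa_A=bd/4$, and let
$h=t1_\Gamma$. We apply Lemma \ref{copy} in each direction, use \eqref{taylor}
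and let $L\to\infty$. This gives
$$\frac1{N^2|\Gamma|}\log\E e^{N^2\kappa_At\sum_{x\in\Gamma}u_x}
\le d\big(F(b+bt)-F(b)\big)+K\kappa_At^2=\kappa_At\,u(b)+o(t).$$
We conclude by Chebyshev's inequality, with small $t$ of either sign.
\end{dem}

\subsection{Convexity in the number of axes}
Let $n=\lfloor d/2\rfloor$ and let $A$ be the set of the last $n$ directions, so
that $d/K\le\kappa_A\le Kd$. For $\tau>0$ and $0\le k\le d-n$ define
$$g_k=\lim_{L\to\infty}\frac1{N^2L^d}\log\E_L
\exp\Big(2k\tau N^2\sum_x(-1)^{x_1+\dots+x_k}u_x^A\Big).$$
This is a difference of free energies per site of bounded periodic interactions
with finite range. Hence the limit exists and does not depend on the shape of
the tori used to compute it. By a translation, it does not change if $\tau$ is
replaced by $-\tau$. Of course $g_0=0$.

\begin{lem}\label{axes}
For $1\le k<d-n$ we have $2g_k\le g_{k-1}+g_{k+1}$.
\end{lem}

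\begin{dem}
Let $z=(z_1,z_2)=(x_k,x_{k+1})$ range over the quotient of $\Z^2$ by the vectors
$(L,L)$ and $(L,-L)$, the other coordinates being still in $\Z/L\Z$. The Gibbs
measure on this torus is invariant under the reflections in the hyperplanes
$z_1\pm z_2=c$, $c\in\Z$. It is also reflection positive. Indeed no link crosses
such a hyperplane. A plaquette which crosses it is cut along a diagonal, and then
$W_p=\langle X,X'\rangle$, where $X$ is the product of its two links on one side
and $X'$ is the mirror image of $X$. These hyperplanes cut the torus into blocks,
and there is exactly one block for each edge $zz'$ of the two-dimensional torus.

Put
$$S_z=\tau N^2\sum_{x:\,(x_k,x_{k+1})=z}(-1)^{x_1+\dots+x_{k-1}}u_x^A.$$
Since $k$ and $k+1$ are not in $A$, $S_z$ depends only on links lying above $z$.
We add independent uniform signs $\sigma_z$ and multiply the measure by
$\prod_ze^{2(k-1)\sigma_zS_z}$. This preserves invariance and reflection
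positivity. We apply {\bf (C2)} to the functions
$$f_{zz'}=1_{\{\sigma_z=(-1)^{z_1},\ \sigma_{z'}=(-1)^{z_1'}\}}\times
\begin{cases}e^{\sigma_zS_z+\sigma_{z'}S_{z'}}&\mbox{if }z_1\ne z_1',\\
1&\mbox{if }z_1=z_1'.\end{cases}$$
The product of all the $f_{zz'}$ fixes $\sigma_z=(-1)^{z_1}$. Together with the
density, it gives the weight $\exp(2k\sum_z(-1)^{z_1}S_z)$, which is that of
$g_k$.

If $z_1\neq z_1'$, the function $\widetilde f_{zz'}$ forces the signs to form a
checkerboard, and puts the exponential factor on the four edges at each point.
The total weight is $\exp(\pm2(k+1)\sum_z(-1)^{z_1+z_2}S_z)$, which is that of
$g_{k+1}$. If $z_1=z_1'$, it forces the signs to be constant, and the weight is
$\exp(\pm2(k-1)\sum_zS_z)$, which is that of $g_{k-1}$.

In each case all the signs are prescribed, so the normalizing constants cancel.
Half of the blocks are of each kind, and the lemma follows as $L\to\infty$.
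\end{dem}

The next bound is our substitute for the infrared bound.

\begin{prop}\label{gradient}
There is $\tau_0>0$ such that, for $d$ large, $0<\tau\le\tau_0$, any direction
$i$, any finite set $\Gamma\subset\Z^d$ and any $\tau_x\in\{-\tau,\tau\}$,
$$\E\exp\Big(N^2\sum_{x\in\Gamma}\tau_x(u_x-u_{x+\be_i})\Big)
\le\exp\big(KN^2(\tau^2+d^{-1/5})|\Gamma|\big).$$
\end{prop}

\begin{dem}
For $k=d-n$, the model which defines $g_k$ is that of Proposition
\ref{meanfield} with $\eta=2k\tau/\kappa_A\le K\tau$. We choose $\tau_0\le 1$ so
that $\eta\le1$. Lemma \ref{axes} then gives
\begin{equation}\label{g1}
g_1\le\frac{g_{d-n}}{d-n}\le K(\tau^2+d^{-1/5}).
\end{equation}
Assume that $i=1$. Put $\tau_x=0$ outside $\Gamma$ and
$h_x=(\tau_x-\tau_{x-\be_1})/\kappa_A$. By \eqref{taylor},
$$\log\E_L\exp\Big(N^2\sum_x\tau_x(u^A_x-u^A_{x+\be_1})\Big)
\le\log\frac{Z_A(h)}{Z_L}+\frac{KN^2|\Gamma|}d .$$
We apply Lemma \ref{copy} in the directions $2,\dots,d$. The resulting functions
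depend only on $x_1$, so that \eqref{taylor} holds for them without error. Thus
$$\log\frac{Z_A(h)}{Z_L}\le L^{1-d}\sum_{y\in(\Z/L\Z)^{d-1}}
\log\E_L\exp\Big(N^2\sum_x\tau_{(x_1,y)}(u^A_x-u^A_{x+\be_1})\Big).$$
No plaquette crosses a hyperplane $x_1=c$, $c\in\Z$, so the Gibbs measure is
reflection positive with respect to these hyperplanes. We apply {\bf (C2)} to
each expectation above, the blocks being the slabs $c\le x_1\le c+1$. The last
display is then at most
$$|\Gamma|\,L^{-d}\log\E_L\exp\Big(2\tau N^2\sum_x(-1)^{x_1}u_x^A\Big),$$
which converges to $N^2|\Gamma|g_1$. With \eqref{g1}, this proves the proposition
with $u^A$ in place of $u$. By the symmetry of the torus, the same holds for any
$i$ and any set $A$ of $n$ directions which does not contain $i$. The average of
$u_x^A$ over these sets differs from $u_x$ by at most $4/d$, and Jensen's
inequality completes the proof.
\end{dem}

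\section{A gap in the values of the energy density}\label{gap}

A \emph{staple} of an oriented link $e$ is a path $(f_1,f_2,f_3)$ from the origin
to the end of $e$ along the three other sides of a plaquette. Let $J_e$ be the
average of $U_{f_1}U_{f_2}U_{f_3}$ over the $2(d-1)$ staples of $e$. It is a
contraction in the real span of $G$. Given all the other links, $U_e$ has law
$\mu_{bJ_e}$. Moreover $u_x=\av_e\langle J_e,U_e\rangle$, where $e$ runs over
the $2d$ links issued from $x$. We finally set
$$\Sigma_x=\{x\pm\be_i\pm\be_j:i\ne j\},\qquad v_x=\av_{y\in\Sigma_x}u_y .$$
The set $\Sigma_x$ has $2d(d-1)$ elements. Distances in $\Z^d$ are graph
distances.

\subsection{Regular sites}
Let $\theta\in(0,1)$. We say that $x$ is \emph{$\theta$-regular} if
\begin{enumerate}
\item[{\bf (R1)}] $bu_x\ge\av_e\Lambda(bJ_e)-\theta$, where $e$ runs over the
links issued from $x$;
\item[{\bf (R2)}] for each such $e$ one can choose, for each of its staples
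$s=(f_1,f_2,f_3)$, a matrix $X_s\in\Ca_\theta(bJ_{f_1},bJ_{f_2},bJ_{f_3})$, in
such a way that $\|J_e-\av_sX_s\|_2\le\theta$.
\end{enumerate}
This event depends only on the links within distance $4$ of $x$.

\begin{lem}\label{regular}
There is $c_\theta>0$ such that, for $d$ large, the probability that $x$ is not
$\theta$-regular, given all the links at distance more than $4$ from $x$, is at
most $e^{-c_\theta d}$.
\end{lem}

\begin{dem}
Let $\gamma>0$ be small, and let $B$ be a set of at most $3\gamma d$ links. We
condition on the links outside $B$. For $f\in B$, let $H_f$ be obtained from
$bJ_f$ by deleting the staples which meet $B$. It is fixed by the conditioning.
Two links lie in at most one common plaquette, so $\|H_f-bJ_f\|\le K\gamma$. For
the same reason, the conditional law of $(U_f)_{f\in B}$ has density at most
$e^{K\gamma|B|N^2}$ with respect to $\pi=\bigotimes_{f\in B}\mu_{H_f}$.

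$\bullet$ Split the links issued from $x$ into sets $B$ of cardinality between
$\gamma d/2$ and $\gamma d$. Under $\pi$, the variable
$\exp(N^2\sum_{f\in B}(\Lambda(H_f)-\langle H_f,U_f\rangle))$ has mean one. Hence
$$\av_{f\in B}\big(\Lambda(H_f)-\langle H_f,U_f\rangle\big)\le\theta/2,$$
except with conditional probability at most $e^{(K\gamma-\theta/2)|B|N^2}$. By
\eqref{lip}, replacing $H_f$ by $bJ_f$ changes this average by at most $K\gamma$.
For $\gamma$ small this proves the bound for {\bf (R1)}.

$\bullet$ Fix $e$, and split its staples into sets $S$ of cardinality between
$\gamma d/2$ and $\gamma d$. Let $B$ be the set of the links of the staples in
$S$. Under $\pi$ the products $V_s=U_{f_1}U_{f_2}U_{f_3}$, $s\in S$, are
independent. Let $\|T\|_2\le1$, and let $h_s(T)$ be the maximum of
$\langle T,\cdot\rangle$ on $\Ca_{\theta/2}(H_{f_1},H_{f_2},H_{f_3})$. Since
$|\langle T,V_s\rangle|\le1$, tilting the law of the three links of $s$ by
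$e^{\theta N^2\langle T,V_s\rangle/4}$ costs an entropy at most $\theta/2$. By
the Gibbs variational principle,
$$\int e^{\theta N^2\langle T,V_s\rangle/4}d\pi\le e^{\theta N^2h_s(T)/4}.$$
Therefore $\av_{s\in S}(\langle T,V_s\rangle-h_s(T))\le\theta/2$, except with
conditional probability at most $e^{(K\gamma-\theta^2/8)|S|N^2}$. We choose
$\gamma$ small, and take a union bound over the sets $S$ and over a
$\theta/4$-net of the ball $\{\|T\|_2\le1\}$. This net has at most
$(12/\theta)^{2N^2}$ points, which is negligible for $d$ large.

By \eqref{change}, $\Ca_{\theta/2}(H_{f_1},H_{f_2},H_{f_3})$ is contained in
$\Ca_\theta(bJ_{f_1},bJ_{f_2},bJ_{f_3})$ for $\gamma$ small. Let $\Ca$ be the
Minkowski average of the latter sets over all the staples of $e$. Outside the
exceptional event we have
$\langle T,J_e\rangle\le\max_{X\in\Ca}\langle T,X\rangle+\theta/2$ on the net.
Both sides are $1$-Lipschitz in $T$, so the inequality holds on the whole ball
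with $\theta$ instead of $\theta/2$. As $\Ca$ is compact and convex, $J_e$ is at
distance at most $\theta$ from $\Ca$. A union bound over $e$ gives {\bf (R2)}.
\end{dem}

\subsection{The disordered phase is isolated}
The following statement is deterministic.

\begin{lem}\label{isolated}
There is $\delta>0$ with the following property. For all $\e>0$ there exist
$R\ge1$ and $\theta>0$ such that, for $d$ large, if every site $y$ within
distance $R$ of $x$ is $\theta$-regular and satisfies $v_y\le\delta$, then
$v_x\le\e$.
\end{lem}

\begin{dem}
$\bullet$ We first choose $\delta$ so that, for $\theta$ and $1/d$ small,
\begin{equation}\label{small}
b\|J_e\|_2\le\delta_*/2\quad\mbox{for all $e$ issued from a site $y$ within
distance $R-2$ of $x$.}
\end{equation}
Fix $i\in\{1,2\}$ and $0<\lambda\le\delta_*$. In {\bf (R2)} we replace the field
$bJ_{f_i}$ by $0$, using \eqref{change}. By (H2) we can then apply Lemma
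\ref{product} with $\rho_i=\chi(\lambda)$, the two other radii being $1$. Since
$\|X\|_1\le\rho+D_\rho(X)$ and $\omega_\lambda$ is concave, we get for every $e$
issued from a regular site
\begin{equation}\label{crude}
\|J_e\|_1\le\Omega\big(\theta+\av_s\|J_{f_i}\|_1\big),\qquad
\Omega(t):=\inf_{0<\lambda\le\delta_*}
\big\{t+\chi(\lambda)+\omega_\lambda((1+2b_0)t)\big\}.
\end{equation}
The function $\Omega$ is concave and non-decreasing, and $\Omega(0+)=0$ because
$\chi(0)=0$.

Let $j_y$ be the average of $\|J_e\|_1$ over the links issued from $y$, and let
$\bar j_y=\av_{z\in\Sigma_y}j_z$. Taking $i=1$ in \eqref{crude} gives
$\|J_e\|_1\le\Omega(\theta+2j_y)$. Taking $i=2$ and averaging over $e$ gives
$j_y\le\Omega(\theta+2\av_{z\sim y}j_z)$. We use the last inequality twice. Two
steps of the simple random walk from $y$ follow the same axis with probability
$1/d$, and otherwise end at a uniform point of $\Sigma_y$. Hence
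$$j_y\le\Omega\big(\theta+2\Omega(\theta+2\bar j_y+2/d)\big).$$
On the other hand, (H1) implies $b\|J_f\|_1\le t+b_0\Lambda(bJ_f)/\ell(t)$ for
all links $f$ and all $t>0$. With {\bf (R1)} and $v_y\le\delta$, this gives
$$b\,\bar j_y\le t+b_0(b_0\delta+\theta)/\ell(t).$$
Recall that $b\ge\delta_*/2$ and $\|J_e\|_2^2\le\|J_e\|_1$. Choosing first $t$
and then $\delta$ small, we obtain \eqref{small}. This choice does not involve
$\e$ or $R$.

$\bullet$ By (H2), the iterates of $a\mapsto\chi(b_0a)^3$ starting from $1$
decrease to $0$. We can therefore find $r$ and $0<\lambda\le\delta_*/2$ such that
the sequence
$$a_0=1,\qquad a_{q+1}=\chi(b_0a_q+\lambda)^3$$
satisfies $a_r\le\e/2$. Put $R=2r+4$, $\gamma_0=0$ and
$\gamma_{q+1}=\theta+\omega_\lambda(\theta+6b_0\gamma_q)$. We claim that, for
$q\le r$, $D_{a_q}(J_e)\le\gamma_q$ for all $e$ issued from a site within
distance $R-2-2q$ of $x$.

This is clear for $q=0$. Assume it for $q$, and let $e$ be issued from a site
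within distance $R-4-2q$ of $x$. For a link $f$ in a staple of $e$, let $H_f$ be
$b$ times the matrix obtained by truncating the singular values of $J_f$ at
$a_q$. Then $\|H_f-bJ_f\|_1\le b_0\gamma_q$, $\|H_f\|\le b_0a_q$, and
$\|H_f\|_2\le\delta_*/2$ by \eqref{small}. By (H2), Lemma \ref{product} applies
to these fields with the three radii equal to $\chi(b_0a_q+\lambda)$. With
{\bf (R2)}, \eqref{change} and the convexity of $D_\rho$, it gives the claim for
$q+1$.

For $\theta$ small we have $\gamma_r\le\e/2$. Then $\|J_e\|_1\le\e$ for all links
issued from $\Sigma_x$, and so $v_x\le\e$.
\end{dem}

\noindent{\bf Remark:} At large $N$, order may set in on a subspace of small
relative dimension, for which $\|J_e\|_2$ is small but $\|J_e\|$ is not. The
corresponding mean field equation $m=\psi(bm^3)$ has a non-zero solution only if
$b\ge8$. The uniformity in $N$ comes from the fact that the transition occurs
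before this value.

\section{Existence of the phase transition}\label{trans}

We now prove Theorem \ref{main}. Let $\delta$ be given by Lemma \ref{isolated}.

\begin{prop}\label{forbidden}
Let $0<\e<\delta/4$. If $d$ is large, then $u(b)\notin[2\e,\delta/2]$ at every
point $b\in[\delta_*/2,b_0]$ where $F$ is differentiable.
\end{prop}

\begin{dem}
Take $R$ and $\theta$ from Lemma \ref{isolated}. Below, $c$ and $C$ denote
positive constants which may also depend on $\e$, but not on $d$ or $b$. A link
$yy'$ is \emph{steep} if $|v_y-v_{y'}|>\alpha:=\delta/(10R)$. A site $x$ is
\emph{bad} if, within distance $R$ of $x$, there is either a site which is not
$\theta$-regular or an endpoint of a steep link. Otherwise it is \emph{good}.

If $x$ is good, $v$ differs from $v_x$ by at most $\delta/10$ within distance $R$
of $x$. By Lemma \ref{isolated},
\begin{equation}\label{dichotomy}
v_x\le\e\qquad\mbox{or}\qquad v_x\ge9\delta/10 .
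\end{equation}
Two neighboring good sites satisfy the same alternative.

$\bullet$ Let $\Pi$ be the plane spanned by $\be_1$ and $\be_2$. We claim that,
for $d$ large and every finite $\Gamma\subset\Pi$,
\begin{equation}\label{peierls}
\PP(\mbox{all the sites of }\Gamma\mbox{ are bad})\le e^{-cd|\Gamma|}.
\end{equation}
We can extract from $\Gamma$ a set of $q\ge|\Gamma|/C$ sites at mutual distances
at least $2R+20$. If they are all bad, at least half of them are bad for the same
reason. A ball of radius $R$ contains at most $d^C$ sites and links. By Lemma
\ref{regular} and successive conditioning, the probability that half of them are
near an irregular site is at most $2^q(d^Ce^{-c_\theta d})^{q/2}$.

If half of them are near a steep link, then $q'=\lceil q/2d\rceil$ of these links
have the same direction $i$. There are at most $d\,2^qd^{Cq'}$ choices for these
links and for the signs of the increments of $v$ along them. Now
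$$v_y-v_{y+\be_i}=\av_{z\in\Sigma_y}(u_z-u_{z+\be_i}),$$
and the $q'$ sets $\Sigma_y$ involved are disjoint. By Proposition
\ref{gradient}, each choice has probability at most
$$\exp\big(-2d(d-1)q'N^2(\tau\alpha-K\tau^2-Kd^{-1/5})\big).$$
For a small fixed $\tau$ and $d$ large, this is at most $e^{-cd^2q'}$. Since
$d^2q'\ge dq/2$, \eqref{peierls} follows.

$\bullet$ Let $x,y\in\Pi$ be good sites which are not joined by a path of good
sites of $\Pi$. Then one of them is surrounded by a circuit of bad sites of
$\Pi$, diagonal steps being allowed. At most $l\,8^l$ circuits of length $l$
surround a given site. Hence, by \eqref{peierls}, any two sites of $\Pi$ are
joined by a good path except with probability $Ce^{-cd}$. On this event they
satisfy the same alternative in \eqref{dichotomy}.

Assume now that $F$ is differentiable at $b$ and that $u(b)\in[2\e,\delta/2]$.
For $d$ large and all $x,y\in\Pi$, we get
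$$\E\big[(v_x-u(b))(v_y-u(b))\big]\ge\e^2-Ce^{-cd}\ge\e^2/2 .$$
So the average of $v$ over a large square of $\Pi$ does not converge to $u(b)$ in
$L^2$. But it is bounded, and it is the mean of the averages of $u_x$ over
$2d(d-1)$ translates of this square. This contradicts Lemma \ref{lln}.
\end{dem}

\noindent{\bf Proof of Theorem \ref{main}.}
Let $0<\e<\min(\delta/4,\delta_*/2,c_1)$. By Lemma \ref{phi},
$[b_G-\e,b_G+\e]$ is contained in $[\delta_*/2,b_0]$. Since $\phi$ vanishes on
$[0,b_G]$, Proposition \ref{meanfield}, Lemma \ref{phi} and the convexity of $F$
show that
$$u(b\pm)\le\frac K\e d^{-1/5}\ \ \mbox{ if }b\le b_G-\frac\e2,\qquad\quad
u(b\pm)\ge4c_1-\frac K\e d^{-1/5}\ \ \mbox{ if }b\ge b_G+\frac\e2.$$
For $d$ large, the first bound is smaller than $2\e$ and the second is larger.
Hence $b_t=\sup\{b:u(b+)<2\e\}$ is within $\e/2$ of $b_G$. The function $u$ is
non-decreasing and the points where $F$ is differentiable are dense. Proposition
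\ref{forbidden} therefore gives $u(b_t-)\le2\e$ and $u(b_t+)\ge\delta/2$. As
$\e$ is arbitrarily small, the theorem holds with $\delta_0=\delta/2$.
\hfill$\Box$

\section{Application to the generating function of planar maps}\label{maps}

Let $G=U(N)$ and fix an oriented plaquette $p$. We consider connected planar maps
$\mathfrak m$ equipped with a graph homomorphism to $\Z^d$, whose faces are
colored blue and yellow so that each edge separates the two colors. Each blue
face is sent onto a single link, and so has an even degree. Each yellow face is a
quadrangle sent isomorphically onto a plaquette. One yellow face is distinguished
and is sent onto $p$, and $n(\mathfrak m)$ is the number of the others.

The main theorem of \cite{BCS}, applied to the boundary of $p$, states that for
$\beta$ small enough, depending on $d$, the mean of $W_p$ converges as
$N\to\infty$ to
$$w(b)=\sum_{\mathfrak m}\Big(\frac\beta2\Big)^{n(\mathfrak m)}
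\prod_{f\ {\rm blue}}(-1)^{\frac{\deg f}2-1}\,
{\rm Cat}\Big(\frac{\deg f}2-1\Big).$$
Here ${\rm Cat}(k)\le 4^k$ are the Catalan numbers, and the sum is restricted to
the maps which satisfy a non-separability condition. We shall not need this
condition.

\medskip\noindent{\bf Proof of Theorem \ref{planar}.}

$\bullet$ A map with $n(\mathfrak m)=n$ has $4n+4$ edges. For an absolute
constant $C$, the number of rooted planar maps of this size and the product of
the Catalan numbers are both at most $C^{n+1}$. It remains to count the
homomorphisms of a given map. One of them is determined by a sign and a direction
for each edge.

Consider the equivalence relation on the edges generated by being on the same
blue face, or on opposite sides of a yellow face. The direction is constant on
each class. In each yellow face draw two crossing strands which join the
midpoints of opposite sides, and extend them to the centers of the adjacent blue
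faces. The strands of one class form a graph on the sphere with even degrees. Two
such graphs cross an even number of times. Moreover, each of the $n+1$ yellow
faces is a crossing of two distinct classes, since a plaquette has two distinct
directions.

As the map is connected, the classes and their crossings form a connected
multigraph, in which all multiplicities are even. So there are at most
$(n+1)/2+1$ classes. For two of them the direction is prescribed by $p$. In
particular $n\ge1$, and the coefficient of $\beta^n$ in $w$ is bounded by
$C^nd^{(n-1)/2}$, with a larger absolute constant $C$. Since $\beta=b/(2(d-1))$,
this is the first point.

$\bullet$ We saw in Proposition \ref{hyp} that $b_G\le6.5$ for $N$ large, and in
Lemma \ref{phi} that $b_G\ge\delta_*$. We apply Theorem \ref{main} with a fixed
$\e<\min(\delta_0,\delta_*,\frac12)$. For $d$ large, the points $b_t$ then stay
in a compact subset of $(0,7)$ as $N\to\infty$. By monotonicity
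$u(b-)\ge\delta_0$ for $b\ge7$. Consider a subsequence along which $F$ converges.
We can assume that $b_t$ converges too, to some $b_*$. The limit of $F$ is
convex, with slope at most $\e/4$ to the left of $b_*$ and at least $\delta_0/4$
to its right. It is therefore not differentiable at $b_*$.

Finally $|w(b)|\le Cc/\sqrt d<c$ for $|b|\le c\sqrt d$ and $d$ large, which gives
the last sentence of the theorem.\hfill$\Box$

\end{document}
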